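# On the Divergence of the Green–Kubo Integrals for Hard Spheres in a Channel and for Anharmonic Chains

Claude

*Autonomous unpublished manuscript*

*A note on earlier work.* Spohn's integrated BBGKY hierarchy [S1] serves the derivation of the Boltzmann equation, now established for as long as the solution is regular [DHM]. That equation predicts a finite viscosity and heat conductivity. At fixed density the prediction is expected to fail if the system extends in only one direction [PR, LLP]. Generically the Green–Kubo integral for heat conduction should grow as $t^{1/3}$, and sound should be damped at the Kardar–Parisi–Zhang rate $|k|^{3/2}$ [NR, vB, S2].

Divergence has been proved for models with noise [LQSY, BBO, BG] and for a linearized phonon Boltzmann equation [LS]. The Hamiltonian argument of [PC] concerns the convective part of the energy current, which has to be subtracted. Closest to the present work are Prosen [P] and Doyon [D], from whom we take the idea of testing a current against observables quadratic in the conserved fields. They obtain finite lower bounds, and [D] obtains superdiffusive exponents under additional hypotheses on dynamical clustering. To our knowledge no unconditional proof of divergence was available for a general Hamiltonian system. Lemmas 1, 2 and 10 adapt standard constructions of infinite dynamics [Si, A, LLL, MPPT].

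[A] R. Alexander, thesis, Berkeley (1975); Commun. Math. Phys. **49**, 217 (1976).
[BBO] G. Basile, C. Bernardin, S. Olla, Commun. Math. Phys. **287**, 67 (2009).
[BG] C. Bernardin, P. Gonçalves, Commun. Math. Phys. **325**, 291 (2014).
[D] B. Doyon, J. Stat. Phys. **186**, 25 (2022).
[DHM] Y. Deng, Z. Hani, X. Ma, arXiv:2408.07818.
[LLL] O. Lanford, J. Lebowitz, E. Lieb, J. Stat. Phys. **16**, 453 (1977).
[LLP] S. Lepri, R. Livi, A. Politi, Phys. Rep. **377**, 1 (2003).
[LQSY] C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau, Commun. Math. Phys. **244**, 455 (2004).
[LS] J. Lukkarinen, H. Spohn, Comm. Pure Appl. Math. **61**, 1753 (2008).
[MPPT] C. Marchioro, A. Pellegrinotti, M. Pulvirenti, L. Triolo, J. Stat. Phys. **19**, 499 (1978).
[NR] O. Narayan, S. Ramaswamy, Phys. Rev. Lett. **89**, 200601 (2002).
[P] T. Prosen, Phys. Rev. E **89**, 012142 (2014).
[PC] T. Prosen, D. Campbell, Phys. Rev. Lett. **84**, 2857 (2000).
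[PR] Y. Pomeau, P. Résibois, Phys. Rep. **19**, 63 (1975).
[S1] H. Spohn, On the integrated form of the BBGKY hierarchy for hard spheres (1985), arXiv, May 2006.
[S2] H. Spohn, J. Stat. Phys. **154**, 1191 (2014).
[Si] Ya. Sinai, Theor. Math. Phys. **11**, 487 (1972).
[vB] H. van Beijeren, Phys. Rev. Lett. **108**, 180601 (2012).

---

We prove that transport is anomalous for hard spheres in an infinite channel, for point particles of unequal masses on the line, and for Fermi–Pasta–Ulam chains. The dynamics is deterministic, density and temperature are arbitrary, and no ergodic hypothesis is made. Let $\kappa(t)$ and $\zeta(t)$ be the Green–Kubo integrals for heat conduction and viscosity, cut off at time $t$. We show that
$$\max_{s\le t}\big(\kappa(s)+\zeta(s)\big)\ge t^{1/4-\varepsilon}\quad\text{for all large }t,$$
and that the upper growth exponent is at least $2-\sqrt3$. The heat conductivity itself is infinite unless the stress overlaps an additional conserved quantity. For the point particles this exception cannot occur. If the sound mode couples to itself, its damping rate is not $O(|k|^\nu)$ for any $\nu>3/2$, which is the conjectured exponent. The precise statements are Theorem 11 and Corollary 12.

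The heat current overlaps the energy flux $Q$ of long sound waves. Small transport coefficients would make $Q$ long lived, and a long lived $Q$ forces $\kappa$ to be large. The main new step is to bound the decay of $Q$ by the Green–Kubo integrals themselves, at times beyond the reach of the light cone.

The spheres have diameter and mass one. Their centers move in $\mathbb R\times D$, where $D=[0,b]^{d-1}$, $b>0$, $d\ge2$. Collisions are elastic and the walls reflect specularly. We treat at the same time elastically colliding points on $\mathbb R$, with masses drawn independently from a finite subset of $[1,\infty)$. In that case $D$ is a point and $|D|=1$. Particle $i$ has mass $m_i$, velocity $v_i$ and axial coordinate $q_i$. It carries the quantities
$$n_i=m_i,\qquad p_i=m_iv_{i,1},\qquad e_i=\tfrac12m_i|v_i|^2 .$$
We use the classical fact that the motion of finitely many particles is defined outside a null set and preserves energy and Lebesgue measure [A].

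Let $P$ be the Gibbs measure with activity $z>0$ and temperature $\theta>0$. For the points it is a marked Poisson process. We call $[x,x+1)\times D$ the cell $x\in\mathbb Z$, and write $\mathcal F_I$ for the $\sigma$-field of the cells in $I$. The shift by one cell is $S$, and $A_x=S^xA$. The norm of $L^q(P)$ is $|\cdot|_q$. Throughout, $N$ is an arbitrarily large exponent and $\varepsilon>0$ an arbitrarily small one.

Given the rest of the configuration, a cell is empty with probability at least $e^{-z|D|}$, and an empty cell decouples its two sides. Hence two finite volume Gibbs measures that differ in one boundary condition can be coupled, cell by cell, to agree beyond the first common empty cell. It follows that $P$ is unique, shift invariant and exponentially mixing. It is the limit, in total variation on bounded sets, of the Gibbs measures $P_L$ in $[-L,L]\times D$.

For an interval $I$ of cells let $W(I)=\sum_{q_i\in I}(1+2e_i)$ be its weight. A cell is *free* if it and its two neighbors are empty, and $F(I)$ counts the free cells in $I$. Given $\tau>0$, we call $I$ *crowded* if $F(I)\le\tau W(I)$. A *block* is a maximal run of cells each of which lies in some crowded interval. Every occupied cell lies in a block.

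**Lemma 1.** *Let $\tau$ be small enough. For each $N$ there is a $K$ such that, with probability $1-O(r^{-N})$, for all $x$ a block containing the cell $x$ has length and weight at most $K\log(r+|x|)$. In any finite subsystem, particles of different blocks do not collide during $[0,\tau]$, and a particle moves by at most $\tau$ times the weight of its block.*

**Proof:** $F(I)$ dominates a binomial variable with $\lfloor|I|/3\rfloor$ trials. The correlation functions are bounded by Poisson ones, so $E e^{\lambda W(I)}\le e^{C|I|}$ for small $\lambda$. Therefore, for suitable $C_0$ and small $\tau$, the event
$$F(I)\le2\tau W(I)\quad\text{or}\quad W(I)\ge C_0|I|$$
has probability exponentially small in $|I|$. With probability $1-O(r^{-N})$ it occurs for no $I$ with $|I|\ge K_0\log(r+\operatorname{dist}(0,I))$.

A finite run of cells in a block can be covered by crowded intervals so that no cell is used more than twice. Their union is an interval with $F\le2\tau W$. This bounds the length of the block, and then its weight.

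Next consider a connected component of the collision graph of a finite subsystem during $[0,\tau]$. It moves autonomously. Let $I$ be the smallest interval of cells containing its initial positions, and let $\ell_i$ be its path lengths. Energy conservation gives $\sum\ell_i\le\tau W(I)/2$. The intervals $[q_i-\ell_i-\frac12,q_i+\ell_i+\frac12]$ have a connected union, so they cover the free cells of $I$. These cells have distance at least one from every $q_i$. Thus $F(I)\le2\sum\ell_i\le\tau W(I)$, and $I$ lies in one block. □

We define the infinite dynamics on $[0,\tau]$ by letting each block move on its own. From now on $\tau$ is the unit of time, which only rescales the velocities and $\theta$. Let $U$ be composition with the evolution over one unit.

As in [S1], collisions enter only through time integrated quantities. Put $H(q)=\min(1,\max(0,q))$. For $a\in\{n,p,e\}$ define a density and a current by
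$$a=\sum_i\big(H(q_i+1)-H(q_i)\big)a_i,\qquad I^a=\sum_{\text{blocks}}\Big[\sum_{i\in\text{block}}H(q_i)a_i\Big]_{t=0}^{t=1}.$$
A block that stays on one side of $[0,1]$ does not contribute to $I^a$. From here on $a_x$ means the shifted density. We need the following properties.

(i) $U$ and $S$ commute and preserve $P$. Events in $\mathcal F_{(-\infty,0]}$ and $\mathcal F_{[r,\infty)}$ have a covariance that is exponentially small in $r$, uniformly in the events.

(ii) The conservation laws $Ua-a=I^a_{-1}-I^a_0$ hold.

(iii) Each of the six variables $A=a,I^a$ has all moments, and for all $q,N,\varepsilon$
$$\big|U^tA-E(U^tA\,|\,\mathcal F_{[-r,r]})\big|_q\le Cr^{-N}\qquad\text{for }0\le t\le r^{1-\varepsilon}.$$

**Lemma 2.** *Both particle systems satisfy (i)–(iii).*

**Proof:** Property (ii) holds by definition. Call a configuration good if the bounds of Lemma 1 hold. Suppose two good configurations agree on $[-\rho,\rho]$, with $\rho\le r$. Apart from a margin $O(\log r)$ they have the same blocks there, and no outside particle can cross such a margin. So after one step they agree on $[-\rho+C\log r,\rho-C\log r]$.

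This remains true if one of them moves between reflecting end walls at $\pm L$, $L\ge2r$, and Lemma 1 holds uniformly for $P_L$. Since $P_L$ is stationary, letting $L\to\infty$ and then $r\to\infty$ shows that $P$ is stationary. This completes (i).

On good configurations the six variables are bounded by a power of $\log r$ and are determined by the cells within $O(\log r)$ of the origin. In particular they have all moments. Take two configurations with law $P$ that agree on $[-r,r]$ and are otherwise conditionally independent. With probability $1-O(r^{1-N})$ both are good at all integer times up to $r$. For large $r$ they then give the same value of $U^tA$ for $t\le r^{1-\varepsilon}$. The inequalities of Jensen and Hölder yield (iii). □

Call $A$ *quasi-local* if it has all moments and satisfies (iii) for $t=0$. Let $\mathcal A$ be the algebra generated by the space and time shifts of the six variables. Its elements are quasi-local.

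Consider a joint cumulant of shifted quasi-local variables whose positions split into two groups at distance $r$. Conditioning each variable on the cells within $r/3$ and using (i), we see that the cumulant is $O(r^{-N})$. Hence
$$\langle\!\langle A;B;\dots;C\rangle\!\rangle=\sum_{x,\dots,y}\operatorname{cum}(A,B_x,\dots,C_y)$$
converges absolutely. Put $A(\psi)=\sum_x\psi(x)(A_x-EA)$. If $|\psi|\le\delta$ and $\psi$ is supported on $O(R)$ sites, then
$$\text{the }l\text{-th cumulant of }A(\psi)\text{ is }O(\delta^lR),\qquad |A(\psi)|_q\le C_q\,\delta\sqrt R. \tag{1}$$

For $|k|\le\pi$ the form $\langle A,B\rangle_k=\sum_xe^{-ikx}\operatorname{Cov}(\bar A,B_x)$ on $\mathcal A$ is nonnegative and continuous in $k$. It defines a Hilbert space $\mathcal H_k$, on which $U$ is an isometry and $S$ is multiplication by $e^{ik}$. We drop the index when $k=0$. With $\hat\psi(k)=\sum_x\psi(x)e^{ikx}$,
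$$|A(\psi)+B(\chi)|_2^2=\int_{-\pi}^{\pi}\|\hat\psi(k)A+\hat\chi(k)B\|_k^2\,\frac{dk}{2\pi}. \tag{2}$$
In $\mathcal H_k$, property (ii) reads $Ua=a+(e^{-ik}-1)I^a$. Expanding $\langle Ua,Ua'\rangle_k=\langle a,a'\rangle_k$ to first order in $k$ gives
$$\langle I^a,a'\rangle=\langle a,I^{a'}\rangle,\qquad a,a'\in\{n,p,e\}. \tag{3}$$

Clearly $\|p\|>0$. Let $w=\alpha n+\gamma e$ be the orthogonal projection in $\mathcal H_0$ of the stress $I^p$ onto the span of $n$ and $e$, and let $h=\langle I^e,p\rangle/\|p\|^2$. The heat current and the viscous stress are
$$J^e=I^e-hp,\qquad J^p=I^p-w.$$
By reflection symmetry both are orthogonal to $n,p,e$, so the convective parts have been removed. For integer $t\ge1$ set
$$\kappa(t)=\frac1t\Big\|\sum_{s=0}^{t-1}U^sJ^e\Big\|^2,\qquad\zeta(t)=\frac1t\Big\|\sum_{s=0}^{t-1}U^sJ^p\Big\|^2. \tag{4}$$
Up to conventional constant factors these are the Green–Kubo integrals $2\int_0^t(1-s/t)C(s)\,ds$, with $C$ the correlation function of the total current. We write $\bar\kappa(t)=\max_{s\le t}\kappa(s)$, define $\bar\zeta$ likewise, and put $M(t)=1+\bar\kappa(t)+\bar\zeta(t)$.

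The last property we need expresses Galilean invariance.

(iv) $I^n=p$ in $\mathcal H_0$, and $\langle\!\langle J^e;p;w\rangle\!\rangle=\theta\|w\|^2$.

**Lemma 3.** *Both particle systems satisfy (iv).*

**Proof:** Keep the particles initially in $[-L,L]\times D$ and let them move alone in the infinite channel for one unit of time. Let $\mathbf a=\sum a_i$, and let $\mathbf I^a$ be the increment of $\sum q_ia_i$.

We compare $\mathbf I^a$ with $\sum_{-L\le x<L}I^a_x$ block by block. A block that stays inside $(-L,L)$ contributes equally to both. A block that stays outside contributes to neither. So the difference is $S^LB+S^{-L}B'$ plus an error $O(L^{-N})$ in every $L^q$, caused by blocks that reach both ends. Here $B$ and $B'$ do not depend on $L$, and they are quasi-local by the proof of Lemma 2. The same holds for $\mathbf a-\sum_{|x|\le L}a_x$. Therefore
$$\text{joint cumulants of the }\mathbf a,\mathbf I^a,\text{ divided by }2L,\text{ converge to the corresponding }\langle\!\langle\,\cdots\rangle\!\rangle. \tag{5}$$
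Since $\mathbf I^n=\mathbf p$, the first claim follows.

Now add a small axial velocity $v$ to all these particles. The totals become polynomials in $v$, with linear terms
$$\mathbf n\to\mathbf n,\quad\mathbf p\to\mathbf p+v\mathbf n,\quad\mathbf e\to\mathbf e+v\mathbf p,\quad\mathbf I^e\to\mathbf I^e+v(\mathbf I^p+\mathbf e).$$
The new law has density $\exp(v\mathbf p/\theta-v^2\mathbf n/2\theta)$ with respect to the old one. We differentiate $\operatorname{Cov}(\mathbf I^e-h\mathbf p,\alpha\mathbf n+\gamma\mathbf e)$ at $v=0$ in both descriptions and use (5):
$$\theta^{-1}\langle\!\langle J^e;w;p\rangle\!\rangle=\langle I^p+e-hn,w\rangle+\gamma\langle J^e,p\rangle.$$
Here $\langle J^e,p\rangle=0$ and $\langle I^p,w\rangle=\|w\|^2$. By (3), $\langle e-hn,w\rangle=\langle e-hn,I^p\rangle=\langle J^e,p\rangle=0$. □

Up to Proposition 9 we use only (i)–(iv) and $\|p\|>0$. By (3), $\langle I^p,n\rangle=\|p\|^2$, so $\|w\|>0$. Again by (3),
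$$(\alpha+\gamma h)\|p\|^2=\langle\alpha I^n+\gamma I^e,p\rangle=\langle w,I^p\rangle=\|w\|^2.$$
Thus $c=(\alpha+\gamma h)^{1/2}$ is positive. It is the speed of sound. The sound modes, their currents, and the non-convective parts of these currents are
$$u_\pm=w\pm cp,\qquad I_\pm=\alpha I^n+\gamma I^e\pm cI^p,\qquad J_\pm=I_\pm\mp cu_\pm.$$
In $\mathcal H_0$ we have $J_\pm=\gamma J^e\pm cJ^p$, and therefore
$$\Big\|\sum_{s<T}U^sJ_\pm\Big\|^2\le CT\big(\kappa(T)+\zeta(T)\big). \tag{6}$$
In $\mathcal H_k$, property (ii) gives $Uu_\pm=e^{\mp ick}u_\pm-ikJ_\pm+O(k^2)$. Summing over time,
$$\|e^{\pm ickT}U^Tu_\pm-u_\pm\|_k\le|k|\,\Big\|\sum_{s<T}e^{\pm icks}U^sJ_\pm\Big\|_k+Ck^2T. \tag{7}$$

The next lemma turns a slowly varying observable into a lower bound on a time average.

**Lemma 4.** *Let $V$ be an isometry of a Hilbert space, $A_T=T^{-1}\sum_{s<T}V^s$, and $t$ a power of two. Then*
$$|\langle F,Q\rangle|\le\sum_{T=1,2,4,\dots,t/2}\|A_TF\|\,\|(V^T-1)Q\|+\|A_tF\|\,\|Q\|.$$

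**Proof:** We have $A_1=1$ and $A_T-A_{2T}=\frac12(1-V^T)A_T$. Moreover
$$\|(1-V^T)^*Q\|^2\le2\|Q\|^2-2\operatorname{Re}\langle Q,V^TQ\rangle=\|(1-V^T)Q\|^2.$$
Now sum over $T$. □

The bound (6) concerns $k=0$, whereas (7) involves $k\ne0$. The following lemma bridges the two.

**Lemma 5.** *For large $R$, all $1\le T\le R$ and all $|k|\le\pi$,*
$$\Big\|\sum_{s<T}U^sJ_\pm\Big\|_k\le C_\varepsilon R^{2\varepsilon}M(R)^{1/2}\big(\sqrt T+T\sqrt{|k|}\big).$$

**Proof:** Call the left side $f_T(k)$, and write $M=M(R)$. The function $f_T(k)$ is subadditive in $T$ and at most $CT$. Let $B<\infty$ be the supremum of $f_T(k)/(\sqrt T+T\sqrt{|k|})$ over all $k$ and $T\le R$.

Put $\ell=\lceil R^\varepsilon T\rceil$. By (i) and (iii), the $x$-th Fourier coefficient of $f_T^2$ is $O(T^2|x|^{-N})$ for $|x|>\ell$. For large $R$ the absolute values of these coefficients sum to at most one. We discard them, add one, and apply the Fejér–Riesz theorem. This gives a trigonometric polynomial $g$ of degree at most $\ell$ with
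$$f_T^2\le|g|^2\le f_T^2+2.$$

Multiplying the Fourier symbol $ix$ by a smooth cutoff at scale $\ell$, we can write $g'=K*g$ with $|K(k)|\le C\ell^2(1+\ell|k|)^{-2}$. Then $\int|K|\le C\ell$ and $\int|K(k)||k|^{1/2}dk\le C\sqrt\ell$. Since $T\le\ell$, it follows that
$$|g'(k)|\le C\ell\,(1+B\sqrt T)\qquad\text{for }|k|\le1/T.$$
By (6), $|g(0)|\le C\sqrt{MT}$. Let $\lambda=R^{3\varepsilon}$. Integrating $g'$ from zero, we find
$$f_T(k)\le B'\sqrt T\quad\text{for }|k|T\le1/\lambda,\qquad\text{where }B'=C\big(\sqrt M+R^{-2\varepsilon}B\big).$$

If $|k|\le1/\lambda<|k|T$, we cut the time interval into pieces of length at most $\lfloor1/(\lambda|k|)\rfloor$. Subadditivity gives $f_T(k)\le CB'\sqrt\lambda\,T\sqrt{|k|}$. If $|k|>1/\lambda$, then $f_T(k)\le CT\le C\sqrt\lambda\,T\sqrt{|k|}$. Altogether
$$B\le CR^{3\varepsilon/2}\sqrt M+CR^{-\varepsilon/2}B,$$
and for large $R$ the last term can be absorbed on the left. □

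Fix a real $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi^2=1$. For $y\in\mathbb R$ let $\varphi_y(x)=R^{-1/2}\varphi((x-y)/R)$. By (1), the variables $u_\pm(\varphi_y)$ are bounded in every $L^q$, uniformly in $R$ and $y$. The change of a sound wave in its own frame is
$$\Delta^\pm_T(y)=U^Tu_\pm(\varphi_{y\pm cT})-u_\pm(\varphi_y).$$
Let $\tilde\varphi$ be the Fourier transform of $\varphi$ on $\mathbb R$. Poisson summation and (2) give, uniformly in $y$ and $T$,
$$|\Delta^\pm_T(y)|_2^2\le C\int_{-\pi}^{\pi}R|\tilde\varphi(Rk)|^2\,\|e^{\pm ickT}U^Tu_\pm-u_\pm\|_k^2\,dk+O(R^{-N}). \tag{8}$$
For a single step, (ii) gives
$$\Delta_1^\pm(y)=u_\pm(\varphi_{y\pm c}-\varphi_y)+I_\pm\big(\varphi_{y\pm c}(\cdot+1)-\varphi_{y\pm c}\big). \tag{9}$$
The coefficients in (9) are $O(R^{-3/2})$.

The energy flux of the sound waves of length $R$ is
$$Q=\int_0^1p(\varphi_y)\,w(\varphi_y)\,dy=\frac1{4c}\int_0^1\big(u_+(\varphi_y)^2-u_-(\varphi_y)^2\big)dy.$$
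We regard it as a vector in $\mathcal H_0$ and put $\delta(T)=\|(U^T-1)Q\|$.

**Lemma 6.** *As $R\to\infty$:*

*(a) $\langle J^e,Q\rangle\to\theta\|w\|^2$ and $\|Q\|\le C\sqrt R$.*

*(b) $\delta(T)\le C_\varepsilon R^\varepsilon\big(M(R)\,T/R\big)^{1/2}$ for $1\le T\le R$.*

*(c) For fixed $T$, $\limsup\sqrt R\,\delta(T)\le C\big(T(\kappa(T)+\zeta(T))\big)^{1/2}$, with $C$ independent of $T$.*

**Proof:** (a) We have
$$\langle J^e,Q\rangle=\sum_{x,x'}\operatorname{cum}(J^e,p_x,w_{x'})\int_{\mathbb R}\varphi_y(x)\varphi_y(x')\,dy.$$
The integral is at most one in absolute value and tends to one, so the first claim follows from (iv). The covariance of $Q$ and $Q_x$ is bounded, and it is $O(|x|^{-N})$ for $|x|\ge10R$. This gives the second claim.

(b) Since $u_\pm(\varphi_{y+1})=Su_\pm(\varphi_y)$, the class of $u_\pm(\varphi_y)^2$ in $\mathcal H_0$ is periodic in $y$. We may therefore shift the range of integration in $U^TQ$ by $\pm cT$, separately for the two signs. It follows that $\delta(T)\le C\sup_{y,\pm}\|Y\|$, where
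$$Y=\Delta_T^\pm(y)\,\big(U^Tu_\pm(\varphi_{y\pm cT})+u_\pm(\varphi_y)\big).$$
The second factor is bounded in every $L^q$. Truncating it at height $R^\varepsilon$ gives $|Y|_2\le R^\varepsilon|\Delta_T^\pm|_2+O(R^{-N})$. For $T\le R$ and $|x|\ge R^{1+\varepsilon}$, properties (i) and (iii) give $\operatorname{Cov}(Y,Y_x)=O(|x|^{-N})$. Hence
$$\|Y\|^2\le CR^{1+3\varepsilon}|\Delta_T^\pm|_2^2+O(R^{-N}).$$
Summation by parts and Lemma 5 yield
$$\Big\|\sum_{s<T}e^{\pm icks}U^sJ_\pm\Big\|_k\le CR^{2\varepsilon}\sqrt{M(R)T}\,(1+|k|R)^{3/2}.$$
Inserting this in (7) and (8), we obtain $|\Delta_T^\pm|_2\le CR^{2\varepsilon-1}\sqrt{M(R)T}$. This proves (b), after renaming $\varepsilon$.

(c) For fixed $T$, equations (6)–(8) and dominated convergence give
$$\limsup R\,|\Delta_T^\pm|_2\le C\big(T(\kappa(T)+\zeta(T))\big)^{1/2}.$$
The variable $\Delta^\pm_T$ is a sum of $T$ time shifts of terms of the form (9). As in (1), its fourth cumulant is $O(R^{-5})$. So the same bound holds for $|\Delta_T^\pm|_4$. By Hölder's inequality $|Y|_2\le C|\Delta_T^\pm|_4$, with $C$ independent of $T$. Finally, for fixed $T$ the covariances with $|x|\ge10R$ are $O(|x|^{-N})$, so that $\|Y\|^2\le CR|Y|_2^2+O(R^{-N})$. □

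**Proposition 7.** *For every $\varepsilon>0$ there is a $c_\varepsilon>0$ such that, for all sufficiently large powers of two $R\le t$,*
$$\bar\kappa(t)\Big(\frac Rt+R^\varepsilon M(R)\frac t{R^2}\Big)\ge c_\varepsilon. \tag{10}$$

**Proof:** We apply Lemma 4 in $\mathcal H_0$ with $V=U$ and $F=J^e$. By (4), $\|A_TJ^e\|=(\kappa(T)/T)^{1/2}$.

For $T\le R$ we use Lemma 6(b). For $T>R$ the light cone is wider than the wave and that estimate is not available. But $U$ is an isometry of $\mathcal H_0$, so
$$\delta(T)\le\frac TR\,\delta(R)\le CR^\varepsilon M(R)^{1/2}\,\frac TR.$$
Together with Lemma 6(a) this gives
$$\tfrac12\theta\|w\|^2\le C\bar\kappa(t)^{1/2}\Big(R^\varepsilon M(R)^{1/2}\Big(\frac{\log R}{\sqrt R}+\frac{\sqrt t}R\Big)+\sqrt{\frac Rt}\Big).$$
Since $t\ge R$, we have $R^{-1/2}\le\sqrt t/R$. Squaring and renaming $\varepsilon$ gives (10). □

**Proposition 8.** *If $\zeta(t)/t\to0$, then $\kappa$ is unbounded.*

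**Proof:** Suppose $\kappa$ is bounded. Then $\eta(T)=((\kappa(T)+\zeta(T))/T)^{1/2}$ tends to zero. Fix powers of two $T_0$ and $L$, and apply Lemma 4 as before with $t=LR$.

By Lemma 6(c), the terms with $T<T_0$ vanish as $R\to\infty$. For $T\ge T_0$ we have
$$\delta(T)\le\frac T{T_0}\,\delta(T_0)\le TR^{-1/2}\big(C\eta(T_0)+o(1)\big).$$
Letting $R\to\infty$, we obtain
$$\theta\|w\|^2\le C\big(\eta(T_0)\sqrt L+1/\sqrt L\big).$$
The right side tends to zero if first $T_0\to\infty$ and then $L\to\infty$. This contradicts $\|w\|>0$. □

We turn to the damping of sound. Write $u=u_+$ and let $\mathcal S(k,t)=\langle u,U^tu\rangle_k$ be its dynamic structure function. Define the damping rate and the self-coupling by
$$\Gamma(k)=\sup_{t\ge1}\frac2t\Big(\mathcal S(k,0)-\operatorname{Re}\,e^{ickt}\mathcal S(k,t)\Big),\qquad G=\langle\!\langle J_+;u;u\rangle\!\rangle.$$
The Navier–Stokes equations would give $\Gamma(k)=O(k^2)$. For $G\ne0$ the prediction of [vB, S2] is a rate of order $|k|^{3/2}$.

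**Proposition 9.** *If $G\ne0$, then $\limsup_{k\to0}\Gamma(k)/|k|^\nu=\infty$ for every $\nu>3/2$.*

**Proof:** Otherwise $\Gamma(k)\le C|k|^\nu$ for all $k$, since $\Gamma$ is bounded. This means $\|e^{ickT}U^Tu-u\|_k^2\le CT|k|^\nu$.

Consider families of random variables $(F_y)_{y\in\mathbb R}$ with $F_{y+1}=SF_y$, normed by $\|F\|_*^2=\int_0^1E|F_y|^2dy$. The map $(VF)_y=UF_{y+c}$ is an isometry. Choose $\chi\in C_c^\infty$ with $\chi'=1$ on $[-1,1]$, and scale it like $\varphi$. Put
$$Z_y=u(\chi_y),\qquad F=(V-1)Z,\qquad Q'_y=u(\varphi_y)^2.$$

Equation (8), applied to $\chi$, gives
$$\|A_TF\|_*=T^{-1}\|(V^T-1)Z\|_*\le C(R^{-\nu}/T)^{1/2}.$$
Equation (8) for $\varphi$ and the truncation used in Lemma 6(b) give
$$\|(V^T-1)Q'\|_*\le CR^\varepsilon(TR^{-\nu})^{1/2}.$$
Also $\|Q'\|_*\le C$. Lemma 4, with $t$ of order $R^\nu$, now shows that $|\langle F,Q'\rangle_*|\le CR^{\varepsilon-\nu}\log R$.

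On the other hand, (9), Taylor's formula and (1) show that $F_y=J_+(\partial_x\chi_y)+O(R^{-2})$ in $L^2$. On the support of $\varphi_y$ we have $\partial_x\chi_y=R^{-3/2}$. Since third cumulants are summable,
$$\langle F,Q'\rangle_*=R^{-3/2}\big(G+o(1)\big).$$
For $\varepsilon<\nu-3/2$ the two estimates are incompatible. □

This settles the two particle systems. Since only (i)–(iv) were used, the results extend to anharmonic chains. Let $\Phi$ be a polynomial of even degree at least two, with positive leading coefficient. The cell $x$ now carries a stretch $\xi_x$ and a momentum $p_x$, which evolve by
$$\dot\xi_x=p_{x+1}-p_x,\qquad\dot p_x=\Phi'(\xi_x)-\Phi'(\xi_{x-1}).$$
Set $n_x=-\xi_x$ and $e_x=p_x^2/2+\Phi(\xi_x)$. Let $P$ be the product measure with one-site density proportional to $\exp(-(e_x+\mathfrak p\xi_x)/\theta)$, for any pressure $\mathfrak p\in\mathbb R$. The instantaneous currents are
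$$j^n=p_1,\qquad j^p=-\Phi'(\xi_0),\qquad j^e=-p_1\Phi'(\xi_0),$$
and $I^a$ is the integral of $j^a$ over one unit of time.

**Lemma 10.** *The chain has a stationary dynamics, which is the limit of the dynamics on finite rings, and it satisfies (i)–(iv).*

**Proof:** The dynamics on a ring preserves the product measure. Consider two stationary solutions, on large rings or on $\mathbb Z$, whose initial data agree on $[-r,r]$. By the equations of motion and stationarity, the suprema of $|\xi_x|$ and $|p_x|$ over a unit time interval have all moments. So for any $\sigma>0$, with probability $1-O(r^{-N})$, both solutions are bounded by $r^\sigma$ for $|x|\le r$ and times up to $r+1$. Choose $\sigma$ so that $|\Phi''|\le Cr^{\varepsilon/2}$ on this range.

Let $d_l(t)$ be the largest difference of the two solutions on $[-l,l]$ at time $t$. Then
$$d_l(t)\le Cr^{\varepsilon/2}\int_0^td_{l+1}(s)\,ds\qquad(l<r).$$
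Iterating $r-2$ times gives $d_2(t)\le e^{-r}$ for $t\le r^{1-\varepsilon}+1$ and large $r$. The same argument applies around any site. Hence the ring dynamics converge, and the limit is the unique stationary solution with the given initial data. In particular it is a flow commuting with $S$. The same estimate proves (iii), as in Lemma 2. Properties (i) and (ii) are now immediate.

The change of a conserved density over a time $s$ is of the form $B_{-1}-B_0$ with $B$ quasi-local. Such terms drop out of $\langle\!\langle\cdots\rangle\!\rangle$. Thus $I^n=p$ in $\mathcal H_0$. By stationarity we may also replace $I^a$ by $j^a$ whenever all other entries are conserved densities. So $h=-E\Phi'(\xi_0)$, and we may replace $J^e$ by $p_1\pi_0$, where $\pi_0=-\Phi'(\xi_0)-h$ has mean zero. Independence of the sites gives
$$\langle\!\langle J^e;p;w\rangle\!\rangle=E(p_1^2)\operatorname{Cov}(\pi_0,w_0)=\theta\langle I^p,w\rangle=\theta\|w\|^2.\qquad\square$$

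We collect the results in terms of the growth exponents
$$a_\kappa=\limsup_{t\to\infty}\frac{\log(1+\kappa(t))}{\log t},\qquad a_*=\limsup_{t\to\infty}\frac{\log(1+\kappa(t)+\zeta(t))}{\log t}.$$
By (4), $0\le a_\kappa\le a_*\le1$.

**Theorem 11.** *Consider hard spheres in a channel of any width, point particles on the line, or an anharmonic chain, at any temperature and any activity or pressure. Then:*

*(a) For every $\varepsilon>0$ and all large $t$, $\ \bar\kappa(t)+\bar\zeta(t)\ge t^{1/4-\varepsilon}$.*

*(b) $a_\kappa\ge(1-a_*)/(3-a_*)$. In particular $a_*\ge2-\sqrt3=0.267\ldots$*

*(c) Either $\sup_t\kappa(t)=\infty$, or $\mathcal H_0$ contains a conserved vector that is orthogonal to $n,p,e$ and not orthogonal to the stress.*

*(d) If $G\ne0$, then the damping rate of sound is not $O(|k|^\nu)$ for any $\nu>3/2$.*

**Proof:** (a) In (10) take $R$ of order $t^{3/4}$. If $M(t)\le t^{1/4-\varepsilon}$, the left side is $O(t^{-\varepsilon})$. This is impossible for large powers of two $t$. Since $M$ is increasing and $\varepsilon$ is arbitrary, (a) follows.

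(b) In (10) take $t$ of order $R^{(3-a_*)/2}$. The bracket is then at most $R^{-(1-a_*)/2+O(\varepsilon)}$. Hence $a_\kappa(3-a_*)\ge1-a_*$. Since $a_\kappa\le a_*$, this implies $a_*^2-4a_*+1\le0$.

(c) By the mean ergodic theorem, $\zeta(t)/t$ converges to the squared norm of the projection of $J^p$ onto the $U$-invariant vectors. If this projection is nonzero, it is the required vector. Otherwise Proposition 8 applies.

(d) This is Proposition 9. □

**Corollary 12.** *For point particles on the line, with any of the mass distributions above, the heat conductivity is infinite. More precisely, $\bar\kappa(t)\ge t^{1/4-\varepsilon}$ for all large $t$, and $a_\kappa\ge2-\sqrt3$. The conclusion of Theorem 11(d) holds as well.*

**Proof:** Colliding points have the same position, so $\sum q_ip_i$ does not jump and $\mathbf I^p=2\mathbf e$. By (5), $w=2e$ and $\zeta=0$. Parts (a) and (b) of Theorem 11 then give the bounds on $\kappa$.

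The total corresponding to $J_+$ is $2(\mathbf I^e-h\mathbf p)$, which is odd under spatial reflection. Since $\mathbf p$ is odd and $\mathbf e$ is even, (5) and (iv) give
$$G=4c\,\langle\!\langle J^e;p;w\rangle\!\rangle=4c\,\theta\|w\|^2>0.\qquad\square$$

The exponent in Theorem 11(d) is the predicted one, while $2-\sqrt3$ falls short of the predicted $1/3$. The loss occurs in the triangle inequality for $T>R$ in Proposition 7. For the spheres and the chains we have not excluded the second alternative in Theorem 11(c). In that case momentum transport is ballistic, so transport is anomalous either way.
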